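\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\setlist{leftmargin=2em}

\newcommand{\M}{\mathbf M}
\newcommand{\Su}{\mathcal S}
\newcommand{\Sg}{\mathcal S^{\mathrm{geo}}}
\newcommand{\St}{\mathcal S^{\mathrm{top}}}
\newcommand{\Gr}{\mathcal G_2}
\newcommand{\Ha}{\mathbb H^2}
\newcommand{\Ho}{\mathbb H^3}
\newcommand{\D}{\mathbb D}
\newcommand{\X}{\mathcal X}
\newcommand{\Ne}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\pr}{\mathsf P}
\newcommand{\II}{\mathrm{II}}
\newcommand{\nn}{\mathbf n}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

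\begin{document}

\title[Limiting measures of random surfaces]{The limiting measures of random surfaces in a closed hyperbolic three manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the two conjectures of Kahn, Markovi\'c and Smilga on random nearly geodesic surfaces in a closed hyperbolic 3-manifold $\M$. Surfaces counted by area equidistribute, so every geometrical limiting measure is Liouville. If $\M$ contains a totally geodesic surface, then for each fixed small $\eps$ almost every $(1+\eps)$-quasifuchsian surface counted by genus is a cover of a totally geodesic surface of least genus. This determines the topological limiting measure and gives an asymptotic formula for the number of such surfaces. We also show that the growth rate of the count by area has a term of order $\eps^2$ whose coefficient does not depend on $\M$.
\end{abstract}

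\maketitle

\section{Introduction}

Throughout, $\M=\Gamma\backslash\Ho$ is a closed oriented hyperbolic 3-manifold. One can choose a nearly geodesic surface in $\M$ at random by bounding its area or by bounding its genus. We recall both models as they appear in Kahn--Markovi\'c--Smilga \cite{KMS}. A $K$-quasicircle is the image of a round circle under a $K$-quasiconformal homeomorphism of the sphere.

\begin{definition}
Let $\Su_\eps$ be the set of conjugacy classes of closed orientable quasifuchsian surface subgroups of $\Gamma$ whose limit sets are $(1+\eps)$-quasicircles.
\end{definition}

We always take $\eps$ small. Then each $\Sigma\in\Su_\eps$ is represented by a unique minimal surface \cite{U,Se}, which has least area in its homotopy class. Write $\Area(\Sigma)$ for this area and $g(\Sigma)$ for the genus, and put
\[
\Sg_\eps(T)=\{\Sigma\in\Su_\eps:\Area(\Sigma)\le T\},\qquad
\St_\eps(g)=\{\Sigma\in\Su_\eps:g(\Sigma)\le g\}.
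\]

\subsection{Limiting measures}
Let $f\colon S\to\M$ be the conformal minimal immersion representing $\Sigma$. Its tangent planes define a map from $S$ to the Grassmann bundle $\Gr(\M)$. The image of the normalised hyperbolic area of $S$ is a probability measure $\mu(\Sigma)$. An \emph{$\eps$-geometrical limiting measure} is a weak-$*$ limit of the averages of $\mu(\Sigma)$ over $\Sg_\eps(T)$ along a sequence $T\to\infty$. A \emph{geometrical limiting measure} is a limit of such measures along a sequence $\eps\to0$. The topological limiting measures are defined in the same way from $\St_\eps(g)$.

The bundle $\Gr^+(\M)$ of oriented planes is foliated by the lifts of oriented geodesic planes. Its closed leaves are the oriented totally geodesic surfaces. An orientable totally geodesic surface gives two leaves, and a non-orientable one gives a single leaf, its orientation cover. If closed leaves exist, let $h_0$ be their least genus, let $\X_0$ be the finite set of leaves of genus $h_0$, and let $\mathcal H_{h_0}\subset\Gr(\M)$ be the image of their union.

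\subsection{The main results}
It is proved in \cite{KMS} that the Liouville part of a geometrical limiting measure has mass bounded away from zero, and that the Liouville part of a topological one vanishes if $\M$ has a closed leaf. In \cite[\S1.3]{KMS} it is conjectured that the former measure is Liouville and that the latter is supported on $\mathcal H_{h_0}$. We prove both conjectures in stronger forms.

\begin{theorem}\label{thm-geo}
Let $U$ be a weak-$*$ neighbourhood of the Liouville probability measure on $\Gr(\M)$. For every sufficiently small $\eps$, the proportion of $\Sigma\in\Sg_\eps(T)$ with $\mu(\Sigma)\in U$ tends to $1$ as $T\to\infty$. In particular, every geometrical limiting measure is Liouville.
\end{theorem}

\begin{theorem}\label{thm-ent}
There is a constant $\kappa_0\in(0,9]$, independent of $\M$, such that
\[
\lim_{T\to\infty}\frac{\log|\Sg_\eps(T)|}{T\log T}
=\frac1{2\pi}\Big(1+\frac{\kappa_0}{4}\eps^2+o(\eps^2)\Big)\qquad\text{as }\eps\to0 .
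\]
\end{theorem}

The constant $\kappa_0$ is given by an extremal problem for quadratic differentials (Definition \ref{def-k0}). In the topological model there is no need to let $\eps\to0$.

\begin{theorem}\label{thm-top}
Suppose that $\M$ contains a closed totally geodesic surface. There is $\eps_0(\M)>0$ such that for each $\eps\le\eps_0$ the following hold as $g\to\infty$.
\begin{enumerate}
\item The proportion of classes in $\St_\eps(g)$ that are covers of a leaf in $\X_0$ tends to $1$.
\item $|\St_\eps(g)|\sim|\X_0|\,(n!)^{2h_0-2}$, where $n=\lfloor(g-1)/(h_0-1)\rfloor$.
\item The average of $\mu(\Sigma)$ over $\St_\eps(g)$ converges to the normalised area measure on $\mathcal H_{h_0}$.
\end{enumerate}
In particular, this area measure is the only topological limiting measure.
\end{theorem}

If $\M$ has no closed leaf, all limiting measures are Liouville by Ratner's theorem. So the geometrical and topological limiting measures are now known for every $\M$.

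\begin{remark}
We do not compute $\kappa_0$, and we do not decide whether the $\eps$-geometrical limiting measure is unique for fixed $\eps$. We count conjugacy classes only, not commensurability classes.
\end{remark}

\subsection{Earlier work}
Kahn and Markovi\'c proved that $\Su_\eps$ is nonempty \cite{KM2}. Building on Masters \cite{Ma}, they showed that the number of surface subgroups of genus $g$ lies between two functions of the form $(cg)^{2g}$ \cite{KM1}. The leading term $1/2\pi$ in Theorem \ref{thm-ent} is due to Calegari--Marques--Neves \cite{CMN}, and the estimates of \cite{KMS} place the correction between two positive multiples of $\eps^2$. Labourie \cite{La} and Lowe--Neves \cite{LN} found equidistributing sequences of nearly geodesic surfaces. Al Assal \cite{AA} showed that every invariant measure is the limit of some sequence, so the theorems above do depend on the counting.

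\subsection{Outline of the proof of Theorem \ref{thm-geo}}
We start from two observations in \cite{KMS}. A geometrically random surface has large mean square curvature, and a surface has little curvature where it is near a closed leaf. There, each observation loses a constant factor. We remove this loss by identifying the optimal constant.

To first order, the quasicircle constant is a norm of the second fundamental form, and $\kappa_0$ is the largest mean square of a form of norm one. If a surface has positive mass near a closed leaf, we can add a quadratic differential there almost without raising the norm. So such a surface is not extremal.

It remains to find nearly extremal surfaces in $\M$. The theorem of Rao \cite{Rao} used in \cite{KMS} realises quasifuchsian groups of genus two, whereas we need every genus. We realise an arbitrary model outside a set of small relative area. The construction combines Bowen's perturbation of free groups into lattices \cite{Bo}, a variant of the hamster wheels of Kahn--Wright \cite{KW}, and the good pants surfaces of \cite{KM2}.

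\subsection{Outline of the proof of Theorem \ref{thm-top}}
We split a surface of Euler characteristic $-N$ into a part $\Omega$, which is a partial cover of finitely many closed leaves, and a remainder $Y$ of area about $2\pi m$. The boundary between them is much shorter than $m$. We count the possible $\Omega$ with the sharp exponential constant, using permutations (compare the tiled surfaces of \cite{MaP}). We count the possible $Y$ by the spanning tree method of \cite{KM1}, with a simple version of the wafer-thin disks of \cite{KMS}. The presence of $Y$ then reduces the count by a factor $2^{-m}(m/N)^{m/4}$, up to a fixed power of $N$. Since $m$ must be large when $\eps$ is small, almost every surface has $Y=\emptyset$.

\subsection{How to read this paper}
Section \ref{sec-prelim} is used throughout. Section \ref{sec-geo} deduces Theorems \ref{thm-geo} and \ref{thm-ent} from two lemmas, which are proved in Sections \ref{sec-lin}--\ref{sec-real}. Section \ref{sec-top} deduces Theorem \ref{thm-top} from one lemma, which is proved in Sections \ref{sec-data} and \ref{sec-count}. The two halves are independent.

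\section{Preliminaries}\label{sec-prelim}

\subsection{Notation and conventions}
The letter $C$ and the symbol $O(\cdot)$ stand for constants depending only on $\M$, which may change from line to line. On a closed surface $S$ we use the hyperbolic metric unless we say otherwise. We write $|Z|$ for area, $\Ne_r(Z)$ for the $r$-neighbourhood, and $\langle F\rangle$ for the mean of $F$ over $S$.

An immersed surface has induced metric $\sigma$, second fundamental form $\II$ and shape operator $B$. It is \emph{$t$-flat} if its principal curvatures have absolute value at most $t$. The curvature of $\sigma$ is then $-1+O(t^2)$. So on a closed $t$-flat surface the Ahlfors--Schwarz lemma shows that
\begin{equation}\label{eq-ahl}
\sigma=e^{2v}\cdot(\text{hyperbolic metric}),\qquad v=O(t^2).
\end{equation}

\subsection{Nearly geodesic minimal surfaces}
The minimal surface of $\Sigma\in\Su_\eps$ has principal curvatures $\pm\lambda$, and Seppi \cite{Se} proved that $\lambda\le C\eps$. We orient each $\Sigma$ arbitrarily. Then $f$ lifts to $\Gr^+(\M)$, and $\mu(\Sigma)$ lifts to a measure $\mu^+(\Sigma)$. The next statement combines the invariance of limits \cite{La,LN} with Ratner's theorem \cite{Rat}; see \cite[\S2]{AA}.

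\begin{theorem}\label{thm-ratner}
If $\Sigma_j\in\Su_{\eps_j}$ and $\eps_j\to0$, then every limit of $\mu^+(\Sigma_j)$ is a convex combination of the Liouville measure and the normalised area measures of countably many closed leaves.
\end{theorem}

\subsection{Counting subgroups}
By \cite{KM1},
\begin{equation}\label{eq-km}
|\St_\eps(g)|\le(Cg)^{2g}.
\end{equation}
In particular there are finitely many closed leaves of bounded genus. We also use the following results of M\"uller--Puchta \cite{MP} and Liebeck--Shalev \cite{LS}.

\begin{theorem}\label{thm-mp}
An orientable surface group of genus $h\ge2$ has $(2+o(1))\,n\,(n!)^{2h-2}$ subgroups of index $n$. A non-orientable surface group of Euler characteristic $\chi<0$ has $(n!)^{-\chi+o(1)}$ subgroups of index $n$. The sum of $\psi(1)^{-2}$ over the irreducible characters $\psi$ of $S_n$ is bounded independently of $n$.
\end{theorem}

By the formula of Frobenius, the equation $\prod_{j\le h}[a_j,b_j]=\tau$ has $(n!)^{2h-1}\sum_\psi\psi(\tau)\psi(1)^{1-2h}$ solutions in $S_n$. There are at most $e^{3\sqrt n}$ irreducible characters. Hence, for every $\tau$, the number of solutions is at most
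\begin{equation}\label{eq-frob}
e^{3\sqrt n}\,n!\quad(h=1),\qquad\qquad C\,(n!)^{2h-1}\quad(h\ge2).
\end{equation}

\subsection{The geodesic locus}\label{sec-locus}
Fix a finite set $\X$ of closed leaves. In the hyperboloid model an oriented plane is $P=e^\perp$, with $e$ a unit spacelike vector. A point of $\Gr^+(\Ho)$ is a point $x$ with a unit normal $\nn$. Write
\[
e=-ux+\omega\nn+e^\top,\qquad w^2=u^2+|e^\top|^2,
\]
where $e^\top$ is orthogonal to $x$ and $\nn$. The leaf of $P$ is $\{w=0,\ \omega>0\}$.

There is $\delta_0\in(0,\frac12)$ such that the sets $\{w<\delta_0,\ \omega>0\}$, for the different lifts $P$ of the leaves in $\X$, are disjoint. So $u$, $w$ and the nearest point projection $\pi$ to $P$ descend to a neighbourhood of these leaves in $\Gr^+(\M)$. We set $w=\delta_0$ outside it, and we pull all these functions back to $S$.

On $\{w<\delta_0\}\subset S$, in the metric $\sigma$, we have $e^\top=\nabla u$ and $\frac34\le\omega^2\le\frac54$. The Gauss formula gives
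\begin{equation}\label{eq-hess}
\Hess u=u\,\sigma+\omega\,\II,\qquad \Delta u=2u,\qquad \nabla(w^2)=4u\nabla u+2\omega B\nabla u .
\end{equation}
Hence $|\nabla w|\le w+\frac32\lambda$, and
\begin{equation}\label{eq-lip}
\log(w+\eps)\text{ is $C$-Lipschitz on }S.
\end{equation}
Consequently, on a ball of fixed radius about a point where $w$ is small, $\pi\circ f$ is $C^2$-close to a local isometry onto a leaf when $\eps$ is small.

The following inequality replaces the analysis of rigid subsurfaces in \cite{KMS}.

\begin{lemma}\label{lem-collar}
There is a constant $A\ge1$ such that for $\Sigma\in\Su_\eps$ and $A\eps\le\delta<\delta_0/2$,
\[
\int_{\{w\le\delta\}}\frac{w^2}{w^2+A^2\eps^2}\ \le\ 12\,|\{\delta<w<2\delta\}| .
\]
\end{lemma}

\begin{proof}
Choose $A$ so that $s=A\eps\ge12\sup\lambda$. We compute in the metric $\sigma$. The vector field $V=u\nabla u/(w^2+s^2)$ has $|V|\le\frac12$. With $x=u^2$ and $y=|\nabla u|^2$, formula \eqref{eq-hess} gives
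\[
(w^2+s^2)^2\dv V=2x^2-xy+y^2+s^2(2x+y)-2\omega u\,\sigma(B\nabla u,\nabla u).
\]
We have $2x^2-xy+y^2\ge\frac7{16}(x+y)^2$. The last term has absolute value at most $\frac14sw^3\le\frac18w^2(w^2+s^2)$. Therefore
\[
\dv V\ge\frac14\cdot\frac{w^2}{w^2+s^2}.
\]
Let $\theta$ be $2-w/\delta$, truncated to lie in $[0,1]$. Then $|\nabla\theta|\le3$, and $\int\theta\dv V=-\int\sigma(\nabla\theta,V)$. This proves the inequality for the area of $\sigma$ with constant $6$. Now use \eqref{eq-ahl}.
\end{proof}

\section{The main lemmas and the proofs of Theorems \ref{thm-geo} and \ref{thm-ent}}\label{sec-geo}

\subsection{The defect}
By Gauss--Bonnet,
\[
\kappa(\Sigma):=1-\frac{\Area(\Sigma)}{4\pi(g(\Sigma)-1)}=\frac1{|S|}\int_S\lambda^2\,dA_\sigma .
\]
We call this the \emph{defect}, and we let $\kappa(\eps)$ be its supremum over $\Su_\eps$. The next proposition is the counting argument of \cite[\S\S5--6]{KMS}.

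\begin{proposition}\label{prop-conc}
Fix $\eps$. As $T\to\infty$,
\[
\log|\Sg_\eps(T)|\sim\frac{T\log T}{2\pi(1-\kappa(\eps))}.
\]
For each $s<\kappa(\eps)$, the proportion of $\Sigma\in\Sg_\eps(T)$ with $\kappa(\Sigma)\le s$ tends to $0$.
\end{proposition}

\begin{proof}
A class of area at most $T$ and defect at most $s$ has genus at most $1+T/(4\pi(1-s))$. By \eqref{eq-km}, the logarithm of the number of these is at most $(1+o(1))T\log T/(2\pi(1-s))$.

Conversely, fix $\Sigma_0\in\Su_\eps$. Its subgroups of index $n=\lfloor T/\Area(\Sigma_0)\rfloor$ represent classes in $\Sg_\eps(T)$. The stabiliser in $\Gamma$ of its limit set contains $\Sigma_0$ with some finite index $d$, so at most $dn$ of these subgroups represent any one class. Theorem \ref{thm-mp} gives $\log|\Sg_\eps(T)|\ge(1-o(1))T\log T/(2\pi(1-\kappa(\Sigma_0)))$. Both claims follow on taking $\kappa(\Sigma_0)$ close to $\kappa(\eps)$.
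\end{proof}

\subsection{An extremal problem}
On $\Ha=\D$, with metric $\rho^2|dz|^2$, we identify a Beltrami differential $\xi$ with the traceless symmetric tensor $\operatorname{Re}(\bar\xi\rho^2dz^2)$. It is \emph{harmonic} if $\bar\xi\rho^2$ is holomorphic. The Bergman projection
\[
\pr\xi(z)=\frac3\pi(1-|z|^2)^2\int_\D\frac{\xi(\zeta)}{(1-\zeta\bar z)^4}\,d^2\zeta
\]
maps bounded differentials onto bounded harmonic ones and fixes the latter. It commutes with all isometries and has norm at most $3$. Put
\[
\|\xi\|_*=\inf\{\|\nu\|_\infty:\pr\nu=\pr\xi\}.
\]
For a differential on a closed surface we apply $\pr$ and $\|\cdot\|_*$ to its lift. We do not require $\nu$ to be invariant. For any $\xi$ and $\nu$,
\begin{equation}\label{eq-norm}
\|\xi\|_*\le\|\nu\|_\infty+\|\pr(\xi-\nu)\|_\infty .
\end{equation}

\begin{definition}\label{def-k0}
Let $\kappa_0$ be the supremum of $\langle|\phi|^2\rangle$ over all closed hyperbolic Riemann surfaces and all harmonic $\phi$ on them with $\|\phi\|_*\le1$.
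\end{definition}

Since $\|\phi\|_*\le\|\phi\|_\infty\le3\|\phi\|_*$ for harmonic $\phi$, we have $0<\kappa_0\le9$.

\subsection{The two lemmas}

\begin{lemma}\label{lem-upper}
Suppose that $\Sigma_j\in\Su_{\eps_j}$, $\eps_j\to0$ and $\mu^+(\Sigma_j)\to\mu$. Then $\limsup4\kappa(\Sigma_j)/\eps_j^2\le\kappa_0$. The inequality is strict if $\mu$ gives positive mass to a closed leaf.
\end{lemma}

\begin{lemma}\label{lem-lower}
$\liminf_{\eps\to0}4\kappa(\eps)/\eps^2\ge\kappa_0$.
\end{lemma}

\subsection{Proofs of the theorems}
The lemmas give $\kappa(\eps)=(\kappa_0/4+o(1))\eps^2$. With Proposition \ref{prop-conc} this proves Theorem \ref{thm-ent}.

We claim that, for small $\eps$, every $\Sigma\in\Su_\eps$ with $\kappa(\Sigma)>\kappa(\eps)-\eps^3$ has $\mu(\Sigma)\in U$. Otherwise we find a sequence as in Lemma \ref{lem-upper} with $4\kappa(\Sigma_j)/\eps_j^2\to\kappa_0$ and $\mu(\Sigma_j)\notin U$. Its limit gives no mass to closed leaves, so it is Liouville by Theorem \ref{thm-ratner}. This is a contradiction.

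The claim and Proposition \ref{prop-conc} prove the first assertion of Theorem \ref{thm-geo}. The second follows by taking $U$ closed and convex. \qed

\section{Quasicircles to first order}\label{sec-lin}

\subsection{Locality of the projection}
The pullback of a Beltrami differential by a smooth map means the traceless part of the pulled back tensor.

\begin{proposition}\label{prop-local}
Let $\xi$ and $\xi_j$ be differentials on $\Ha$ bounded by a fixed constant.
\begin{enumerate}
\item If $\xi$ vanishes on the ball $B_R(x)$, then $|\pr\xi(x)|\le Ce^{-R}\|\xi\|_\infty$.
\item If $\theta$ is bounded and $l$-Lipschitz, then $\|\pr(\theta\xi)-\theta\,\pr\xi\|_\infty\le Cl\|\xi\|_\infty$.
\item Let $H_j$ be smooth maps to $\Ha$, defined on balls exhausting $\Ha$, whose derivatives distort lengths by factors tending uniformly to $1$. Suppose that $H_j$ converges locally uniformly to the identity. Then $\pr(H_j^*\xi_j)-\pr\xi_j\to0$ locally uniformly, for any uniformly bounded extensions of $H_j^*\xi_j$.
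\end{enumerate}
\end{proposition}

\begin{proof}
With respect to hyperbolic area, the kernel of $\pr$ has modulus $\frac3{4\pi}\cosh^{-4}(d/2)$ at distance $d$. This gives (1) and (2).

For (3), by (1) we may restrict the integrals to a large fixed ball. For large $j$, path lifting shows that $H_j$ has a bilipschitz inverse there. The derivatives of these inverses converge weakly to the identity, and their Hilbert--Schmidt norms converge to that of the identity. So they converge in $L^2$. After a change of variables, the difference in (3) is therefore the integral of $\xi_j$ against a kernel that tends to $0$ in $L^1$.
\end{proof}

By Arzel\`a--Ascoli, the convergence hypothesis in (3) can always be arranged by composing with isometries and passing to a subsequence.

\subsection{The quasicircle constant}
For an immersion $f$ of a closed oriented surface, let $\phi_f$ be the traceless part of $\II$, regarded as a Beltrami differential by means of the hyperbolic metric.

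\begin{proposition}\label{prop-lin}
Let $f\colon S\to\M$ be $t$-flat, with $t$ small. Then $f$ represents a quasifuchsian surface subgroup, and the least $K$ for which its limit set $\Lambda$ is a $K$-quasicircle satisfies
\[
\log K=2\|\phi_f\|_*+O(t^2).
\]
\end{proposition}

\begin{proof}
By Epstein \cite{Ep}, $f$ lifts to an embedded disc bounded by a quasicircle $\Lambda$. The two hyperbolic Gauss maps $G_\pm$ send this disc $\D$ onto the two components of the complement of $\Lambda$, and they have the same boundary values. They induce on $\D$ the conformal structures of $\sigma((1\pm B)\cdot,(1\pm B)\cdot)$. By \eqref{eq-ahl}, these have Beltrami coefficients $\mu_\pm=\pm\phi_f+O(t^2)$. Placing $G_-$ on the exterior disc by reflection, we get a quasiconformal map of the sphere that takes the circle to $\Lambda$.

Let $\mathcal B$ be the Bers map, normalised to take values in the harmonic differentials and to have derivative $\pr$ at $0$ \cite{GL}. It is bounded and holomorphic, and its fibres are the Teichm\"uller classes. By Cauchy's estimates, $\mathcal B(\nu)=\pr\nu+O(\|\nu\|_\infty^2)$ and $D_\nu\mathcal B=\pr+O(\|\nu\|_\infty)$ near $0$.

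Choose $\nu$ with $\pr\nu=\pr\phi_f$ and $\|\nu\|_\infty\le\|\phi_f\|_*+t^2$. The contraction principle gives harmonic $\psi_\pm=O(t^2)$ with $\mathcal B(\pm\nu+\psi_\pm)=\mathcal B(\mu_\pm)$. Replacing $\mu_\pm$ by these equivalent coefficients does not change the map on the circle. Hence $\log K\le2\|\phi_f\|_*+O(t^2)$.

Conversely, there is a $K^2$-quasiconformal reflection $r$ in $\Lambda$. The maps $r\circ G_-$ and $G_+$ have the same image and boundary values, so their coefficients are equivalent. The coefficient of $r\circ G_-$ is $\mu_-+\xi$, where $\|\xi\|_\infty\le\log K+O(t^2)$. Applying $\mathcal B$ gives $\pr(2\phi_f-\xi)=O(t^2)$. By \eqref{eq-norm}, $2\|\phi_f\|_*\le\log K+O(t^2)$.
\end{proof}

\section{Proof of Lemma \ref{lem-upper}}

For a minimal surface, $\phi_f$ is harmonic by the Codazzi equation. Put $\phi_j=2\phi_{f_j}/\eps_j$. Proposition \ref{prop-lin}, Seppi's bound and \eqref{eq-ahl} give
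\[
\|\phi_j\|_*\le1+o(1),\qquad 4\kappa(\Sigma_j)/\eps_j^2=\langle|\phi_j|^2\rangle+o(1).
\]
This proves the first assertion. Now suppose that $\mu(X)>0$ for a closed leaf $X$, and use Section \ref{sec-locus} with $\X=\{X\}$.

\subsection{The surface is flat near the leaf}
The mass $\mu(\{\delta\le w\le2\delta\})$ tends to $0$ with $\delta$. So Lemma \ref{lem-collar} implies
\begin{equation}\label{eq-flat}
\lim_{\delta\to0}\limsup_{j\to\infty}\frac1{|S_j|}\int_{\{w\le\delta\}}\frac{w^2}{w^2+A^2\eps_j^2}=0 .
\end{equation}
Let $E_j=\{w\le\eps_j\}\subset S_j$ and fix $R\ge1$. By \eqref{eq-lip}, $w/\eps_j$ is bounded on $\Ne_{R+1}(E_j)$, independently of $j$. By \eqref{eq-flat}, the integral of $w^2$ over this set is $o(\eps_j^2|S_j|)$.

The function $v$ in \eqref{eq-ahl} is bounded with bounded Laplacian, so it is bounded in $C^1$. Interior estimates for $\Delta u=2u$, together with the Hessian formula in \eqref{eq-hess}, then give $\lambda(p)^2\le C\int_{B_1(p)}u^2$. Hence
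\begin{equation}\label{eq-small}
\int_{\Ne_R(E_j)}|\phi_j|^2=o(|S_j|).
\end{equation}

\subsection{Adding curvature}
Choose a harmonic $\psi$ on $X$ with $\|\psi\|_\infty=1$. Choose $R_j\to\infty$ so slowly that $w\to0$ uniformly on $\Ne_{R_j}(E_j)$. Let $\psi_j=(\pi\circ f_j)^*\psi$ on this set, and $\psi_j=0$ elsewhere. Proposition \ref{prop-local}(3) gives $\pr\psi_j=\psi_j+o(1)$ uniformly on $\Ne_R(E_j)$.

By \eqref{eq-flat}, the relative area of $\{\eps_j<w\le\delta\}$ tends to $0$ when first $j\to\infty$ and then $\delta\to0$. The restriction of $\mu$ to $X$ is a multiple of area. It follows that
\begin{equation}\label{eq-gain}
\liminf_j\frac1{|S_j|}\int_{E_j}|\psi_j|^2\ \ge\ \mu(X)\langle|\psi|^2\rangle .
\end{equation}

Put $\theta=\max(0,1-d(\cdot,E_j)/R)$ and $\xi_j=(1-\theta)\phi_j+\theta\psi_j$. Proposition \ref{prop-local}(2) gives $\pr\xi_j=\xi_j+O(1/R)+o(1)$. Choose $\nu_j$ with $\pr\nu_j=\phi_j$ and $\|\nu_j\|_\infty\le1+o(1)$. The differential $(1-\theta)\nu_j+\theta\psi_j$ is bounded by $1+o(1)$, and its projection differs from $\pr\xi_j$ by $O(1/R)$. So $\|\pr\xi_j\|_*\le1+O(1/R)+o(1)$ by \eqref{eq-norm}.

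Since $\pr\xi_j$ is a harmonic differential on $S_j$, the definition of $\kappa_0$ gives $\langle|\xi_j|^2\rangle\le\kappa_0+O(1/R)+o(1)$. On the other hand, \eqref{eq-small} and \eqref{eq-gain} give
\[
\langle|\xi_j|^2\rangle\ge\langle|\phi_j|^2\rangle+\mu(X)\langle|\psi|^2\rangle-o(1).
\]
Letting $j\to\infty$ and then $R\to\infty$, we obtain $\limsup\langle|\phi_j|^2\rangle\le\kappa_0-\mu(X)\langle|\psi|^2\rangle<\kappa_0$. \qed

\section{Realising a model surface}\label{sec-real}

In this section we prove Lemma \ref{lem-lower}. Surfaces carry their induced metrics and may be disconnected. We identify the frame bundle with $\Gamma\backslash G$, where $G=\mathrm{PSL}(2,\mathbb C)$, and write $\Phi_s$ for the frame flow.

\subsection{Surfaces through a framed geodesic}
A \emph{framed geodesic} is a closed geodesic $\gamma$ of $\M$, not necessarily primitive, with a frame $x$ whose first vector is tangent to it. If $\gamma$ has length $l$, the \emph{twist} is $d(x,\Phi_lx)$. A closed geodesic on an immersed surface carries a moving frame, made of its tangent, a conormal and the normal. We say that it \emph{$\eta$-follows} $(\gamma,x)$ if, after reparametrisation, this frame stays within $\eta$ of $\Phi_sx$ for $0\le s\le l$.

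\begin{proposition}\label{prop-pants}
For every $\eta>0$ there are $\eta_1\in(0,\eta]$ and $l_0$ such that every framed geodesic of length at least $l_0$ and twist at most $\eta_1$ is $\eta$-followed by a closed geodesic on some closed $\eta$-flat immersed surface.
\end{proposition}

\begin{proof}
We use three facts about the construction of \cite{KM2}, in the form given in \cite{KW}. They hold for small $\varepsilon$ and $R\ge R_0(\varepsilon)$.
\begin{itemize}
\item If the complex length of $\gamma$ is within $2\varepsilon$ of $2R$, the feet of the $(R,\varepsilon)$-good pants with cuff $\gamma$ are $\varepsilon$-dense in its unit normal bundle. This follows from their equidistribution \cite[\S3]{KW}, \cite[Theorem 1.3]{AA}.
\item Each good pants occurs in a closed $(R,\varepsilon)$-good assembly \cite[\S3]{AA}. Its group is $K$-quasifuchsian, where $K\to1$ as $\varepsilon\to0$ \cite[\S2]{KW}.
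\item There is a map from the frames along the cuffs of the corresponding perfect (Fuchsian) assembly to the frames along the cuffs of the good one. It is given by the slow and constant turning normal fields through the feet. For each fixed $D$, it changes the relative position of two frames at distance at most $D$ by $O_D(\varepsilon)$ \cite[Appendix A]{KW}.
\end{itemize}
Take a good pants with a foot near the second vector of $x$, and a closed assembly containing it. Along $\gamma$ the turning frame stays within $O(\varepsilon)$ of $\Phi_sx$. Below, $o(1)$ refers to $\varepsilon\to0$.

The minimal surface of the assembly is $o(1)$-flat by Seppi's bound. Every lifted cuff lies within $o(1)$ of its lift, because the endpoints of the cuff are in the limit set. In a perfect assembly, each point of a lifted cuff is within a universal distance of a point of another lifted cuff that has distance at least $1$ from the first cuff. By the third fact, the corresponding point of the good assembly is within $o(1)$ of the plane of the turning frame. So along $\gamma$ this plane is within $o(1)$ of the tangent plane of the minimal surface. The geodesic on the minimal surface that corresponds to the cuff therefore $o(1)$-follows $(\gamma,x)$.
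\end{proof}

\subsection{Closing up a surface at linear cost}
The first step combines the doubling trick of \cite{KM2} with regluing in covers, as in \cite{KM1}.

\begin{proposition}\label{prop-cap}
Let $\eta$ be small, and let $\eta_1,l_0$ be as above. Let $W$ be a compact immersed surface with geodesic boundary, which extends to $\eta$-flat outer collars of width $3$. Suppose that each boundary curve $\eta$-follows a framed geodesic with twist at most $\eta_1$ and length in $[l_0,l_1]$. Then two copies of $W$ are contained in a closed immersed surface whose remaining part is $C\eta$-flat and has area at most $C(\eta,l_1)$ times the number of boundary curves of $W$.
\end{proposition}

\begin{proof}
Let a boundary curve follow $(\gamma,x)$, with the conormal pointing outwards. Put $p=\lceil1/\eta\rceil$, and for $0\le j\le p$ let $x_j$ be $x$ rotated about $\gamma$ by $j\pi/p$. Proposition \ref{prop-pants} gives a closed surface $Z_j$ with a geodesic $c_j$ that follows $(\gamma,x_j)$. By Scott's theorem \cite{Sc} we may pass to a finite cover in which $c_j$ lifts with degree one and has an embedded collar of width $3$ on each side. The framed geodesics in question form a compact set. So, if we replace $\eta$ by $2\eta$, the $Z_j$ can be taken from a finite list depending only on $\eta$ and $l_1$.

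Cut $Z_j$ along $c_j$. Call the boundary curve at which the conormal points inwards its entrance, and the other its exit. Attach the entrance of $Z_0$ to the first copy of $W$. Attach the exit of $Z_j$ to the entrance of $Z_{j+1}$ for $j<p$. The conormal of $x_p$ is opposite to that of $x$, so we can attach the exit of $Z_p$ to the second copy of $W$.

At each junction, the outer collar of one piece and the inner collar of the other are graphs of $C^2$-norm $O(\eta)$ over a common annulus. This annulus is the helicoid about $\gamma$ given by a normal field that turns at constant rate $O(\eta)$. Interpolating between the two graphs in the middle of the collars makes the junction smooth and $C\eta$-flat. Do this for every boundary curve.
\end{proof}

The second step cuts long boundary curves into curves of bounded length, using rungs as in the hamster wheels of \cite{KW}.

\begin{proposition}\label{prop-close}
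For every small $\eta>0$ there are $\eta'\in(0,\eta]$ and $C(\eta)$ with the following property. Let $Y$ be a compact immersed surface with geodesic boundary curves of length at least $100$. Suppose that $Y$ extends to outer collars of width $100$ and is $\eta'$-flat within distance $100$ of $\partial Y$. Then four copies of $Y$ are contained in a closed immersed surface whose remaining part is $C\eta$-flat and has area at most $C(\eta)\operatorname{length}(\partial Y)$.
\end{proposition}

\begin{proof}
The frame flow is mixing. So, given $\eta'$, there is $l\ge l_0+200$ such that any two frames are within $\eta'$ of the two ends of some orbit segment of length $l$.

Mark points on $\partial Y$ at spacings between $100$ and $200$. At a marked point let $\tau$ be the unit tangent of $\partial Y$ and $n$ the outward conormal. Choose an orbit segment of length $l$ from near the frame $(n,\tau,n\times\tau)$ to near the frame $(-n,\tau,-n\times\tau)$. Its first two vectors span a totally geodesic strip, which we take of half-width $10$.

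Within distance $50$ of either end, the strip and the collar of $Y$ are graphs of $C^2$-norm $O(\eta')$ over one geodesic plane. Deform the strip there so that it continues the collar smoothly. Take two copies of $Y$ with collars of width $10$. Attach the beginning of each strip to the first copy and its end to the second. The result is an immersed surface that is $C\eta'$-flat outside the two copies of $Y$.

Its boundary curves correspond to pairs of consecutive marked points. Each is homotopic to a quadrilateral made of two arcs of $\partial Y$ and the axes of two strips. The sides have length at least $100$, and the angles are $\pi/2+O(\eta')$. As in the hyperbolic plane, the closed geodesic $c$ in this class lies within distance $2$ of the quadrilateral. So it has an outer collar of width $3$. Let $W$ be the surface bounded by these geodesics.

Apart from two arcs of bounded length, $c$ lies in the undeformed strips. Its frame is thus a closed chain of two orbit segments with jumps $O(\eta')$. By the closing lemma, $c$ $O(\eta')$-follows a framed geodesic of twist $O(\eta')$ and length in $[l_0,2l+500]$. Choose $\eta'$ to be a small multiple of $\eta_1$, and apply Proposition \ref{prop-cap} to $W$. The number of boundary curves of $W$ is at most $\operatorname{length}(\partial Y)/100$, and each strip has area $O(l)$.
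\end{proof}

\subsection{The model}
Fix a closed hyperbolic surface $S_0$ and a harmonic $\phi$ on it with $\|\phi\|_*<1$. Choose $\nu$ on $\Ha$ with $\pr\nu=\phi$ and $\|\nu\|_\infty\le1$. We shall construct, for each small $t$, a class $\Sigma$ whose limit set is a $K$-quasicircle, with
\begin{equation}\label{eq-goal}
\log K\le2t+o(t),\qquad\kappa(\Sigma)\ge t^2\langle|\phi|^2\rangle-O(t^3)\qquad(t\to0).
\end{equation}
Since $\langle|\phi|^2\rangle$ can be arbitrarily close to $\kappa_0$, this proves Lemma \ref{lem-lower}.

Put $\eta=t^2$, and take $\eta'$ and $C(\eta)$ from Proposition \ref{prop-close}. Next choose $D\ge1/t$ with $e^{-D/2}$ much smaller than $\eta'$. The integer $n$ below is chosen last.

Let $S_n$ be the cyclic cover of $S_0$ of degree $n$ dual to a nonseparating simple closed geodesic, and let $\alpha$ be one lift of that geodesic. Let $\theta$ be the function $t\,(d(\cdot,\alpha)-D)$ on $S_n$, truncated to lie in $[0,1]$. Put $\phi_n=\pr(\theta\phi)$. By Proposition \ref{prop-local},
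\begin{equation}\label{eq-fade}
\phi_n=\theta\phi+O(t)\ \text{ on }S_n,\qquad\phi_n=O(e^{-D/2})\ \text{ on }\Ne_{D/2}(\alpha).
\end{equation}
The area of $\{\theta<1\}$ is bounded independently of $n$. So $\langle|\phi_n|^2\rangle=\langle|\phi|^2\rangle+O(t)$ for large $n$.

The Gauss equation $\Delta v=-1+e^{2v}+t^2|\phi_n|^2e^{-2v}$ has the supersolution $0$ and a constant subsolution $-Ct^2$. It therefore has a solution $v=O(t^2)$. We obtain a minimal immersion $f_0$ of the universal cover of $S_n$ in $\Ho$, with $\II=t\phi_n$. It is equivariant under a representation $\varrho\colon\pi_1(S_n)\to G$.

Cut $S_n$ along the geodesic of the induced metric homotopic to $\alpha$, and add outer collars of width $200$. This gives a compact surface $Y_0$, immersed in $S_n$, whose fundamental group $F$ is free. By \eqref{eq-fade}, $f_0$ is $\eta'/2$-flat within distance $200$ of the cut.

\subsection{Moving the model into $\M$}
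The following argument is Bowen's \cite{Bo}. Partition $\Gamma\backslash G$ into finitely many Borel sets $Q_i$ of positive measure and small diameter. For each free generator $s$ of $F$, the numbers $q_i=\operatorname{vol}Q_i$ and $q^s_{ij}=\operatorname{vol}(Q_i\varrho(s)\cap Q_j)$ satisfy
\[
\sum_jq^s_{ij}=q_i=\sum_jq^s_{ji}.
\]
These linear equations have integer coefficients. So they have a nonnegative integer solution with the same zero entries.

Using this solution, form a finite set $E$ and a map $x\colon E\to\Gamma\backslash G$ that sends $q_i$ elements to a point of $Q_i$. Let $s$ act by a permutation that moves $q^s_{ij}$ of these elements to elements over $Q_j$. Then $x(es)$ is close to $x(e)\varrho(s)$.

This action defines a finite cover of $Y_0$. Map the copy of a fundamental domain indexed by $e$ into $\M$ by $x(e)f_0$, and patch the maps with a fixed partition of unity. If the $Q_i$ are small enough, the fundamental forms of the resulting immersion are as close as we like, in $C^1$, to those of $f_0$. We require the error to be at most $\eta'/2$.

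Let $Y$ be the core with geodesic boundary of this surface. After passing to a further cover, its boundary curves have length at least $100$. The ratio of the length of $\partial Y$ to the area of $Y$ is at most a constant depending on $S_0$, divided by $n$.

Apply Proposition \ref{prop-close}, and pass to the orientation cover if necessary. We get a closed $Ct$-flat immersion $f\colon S'\to\M$ that is $Ct^2$-flat outside the copies of $Y$. For $n$ large, these copies make up all but a proportion $t$ of the area.

\subsection{The two estimates}
On the copies of $Y$ we have $-\det B=t^2|\phi_n|^2+O(t^3)$. Elsewhere $\det B=O(t^4)$. Gauss--Bonnet gives
\[
2\pi|\chi(S')|-\Area(f)=\int_{S'}(-\det B)\,dA_\sigma\ \ge\ \big(t^2\langle|\phi|^2\rangle-O(t^3)\big)\Area(f).
\]
Replace $S'$ by a component that satisfies the same inequality, and let $\Sigma$ be its class. Since $\Area(\Sigma)\le\Area(f)$, the second estimate in \eqref{eq-goal} follows.

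Now give $S'$ its hyperbolic metric and pass to the universal cover. On each component $U$ of the preimage of the copies of $Y$, the projection to $S_n$ lifts to a map $H\colon U\to\Ha$. By \eqref{eq-ahl}, its derivative distorts lengths by a factor $1+O(t^2)$. Define
\[
\xi=\pm H^*(\theta(\phi-\nu)),\qquad\nu'=\pm H^*(\theta\nu)
\]
on each $U$, with the sign determined by the choice of normal, and extend both by zero. By \eqref{eq-fade},
\[
\phi_f=t(\nu'+\xi)+O(t^2),\qquad\|\nu'\|_\infty\le1+O(t^2).
\]

We claim that $\|\pr\xi\|_\infty\to0$ as $t\to0$. Proposition \ref{prop-local}(2) gives $\pr(\theta(\phi-\nu))=O(t)$. At points of a component $U$ whose distance from $\partial U$ is at least $D/2$, the claim then follows from Proposition \ref{prop-local}(3), because $D\to\infty$. All other points have distance at least $D/3$ from the support of $\xi$, and there it follows from Proposition \ref{prop-local}(1).

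Thus $\|\phi_f\|_*\le t+o(t)$ by \eqref{eq-norm}. Proposition \ref{prop-lin} gives the first estimate in \eqref{eq-goal}, and Lemma \ref{lem-lower} is proved. \qed

\section{The proof of Theorem \ref{thm-top}}\label{sec-top}

From now on $\M$ has a closed leaf. We write $k=2h_0-2$ and $N=2g-2$. The next lemma is proved in Sections \ref{sec-data} and \ref{sec-count}.

\begin{lemma}\label{lem-main}
For every $b>0$ there is $\eps_0>0$ such that the following holds for $\eps\le\eps_0$ and all large $g$. The number of classes in $\Su_\eps$ of genus exactly $g$ that do not cover a leaf in $\X_0$ is at most $N^{-b}(N/ek)^N$.
\end{lemma}

Let $n=\lfloor N/k\rfloor$. Then $(n!)^k\ge(n/e)^{kn}\ge N^{-k}(N/ek)^N$ for large $N$. Apply the lemma with $b=k+2$ and sum over genera. We find that $\St_\eps(g)$ has $o((n!)^k)$ classes that do not cover a leaf in $\X_0$.

It remains to count the covers. Oriented classes that cover $X\in\X_0$ with degree $n$ correspond to conjugacy classes of subgroups of index $n$ in $\pi_1(X)$. A subgroup that is not self-normalising is normal of prime index $p$ in a subgroup of index $n/p$. By Theorem \ref{thm-mp}, the number of these is at most
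\[
\sum_{p\mid n}Cn\,((n/p)!)^k\,p^{kn/p+2}\le Cn^4\,n^{kn/2}=o((n!)^k).
\]
Hence $X$ has $(2+o(1))(n!)^k$ oriented covers of degree $n$. The covers of smaller degree are negligible.

Reversal of orientation is an involution on oriented classes. Suppose that it fixes the class of a self-normalising subgroup of $\pi_1(X)$. Then the stabiliser of the unoriented plane is a non-orientable surface group of Euler characteristic $-k/2$. Our subgroup is the orientation preserving part of a subgroup of index $n$ in that group. By Theorem \ref{thm-mp} there are only $(n!)^{k/2+o(1)}$ of these.

So there are $(1+o(1))|\X_0|(n!)^k$ unoriented covers. This proves (1) and (2). The leaves of $\X_0$ have equal areas and asymptotically equal numbers of oriented covers, and this proves (3). \qed

\section{From geometry to combinatorial data}\label{sec-data}

We use a small constant $c>0$, which will depend only on $\M$. It determines a finite set $\X=\{X_1,\dots,X_r\}\supset\X_0$ of closed leaves and a mesh $\eta$, both chosen in Proposition \ref{prop-colour}. From now on $K$ denotes constants that may depend on $\X$ and $\eta$, but not on $\eps$ or $N$. Constants denoted $C$ do not depend on $c$, $\X$ or $\eta$.

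We then choose a small $\zeta>0$, depending on $K$ and $b$. After that we take $\eps$ small, and finally $N$ large. Let $h_i$ be the genus of $X_i$, and put $k_i=2h_i-2\ge k$.

\subsection{Tiles}
Present each $X_i$ as a convex geodesic $4h_i$-gon with the standard side pairing $\prod_j[a_j,b_j]$ \cite{Ke}. Let $f\colon S\to\M$ represent a class $\Sigma\in\Su_\eps$ of genus $g$. A \emph{tile} is a lift of one of these closed polygons under $\pi\circ f$ that meets $\{w\le\sqrt\eps\}$. Tiles are $C^1$-close to geodesic polygons, and we make their sides geodesic by a small isotopy.

Let $\Omega$ be the union of the tiles, and let $Y$ be the closure of $S\setminus\Omega$. By \eqref{eq-lip},
\begin{equation}\label{eq-sandwich}
w\le K\sqrt\eps\ \text{ on }\Ne_1(\Omega),\qquad w\ge\sqrt\eps/K\ \text{ on }\Ne_1(Y).
\end{equation}
If $Y=\emptyset$, then $f$ is homotopic to the covering $\pi\circ f$ of some $X_i$. Assume from now on that $Y\ne\emptyset$.

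Let $L$ be the number of tile edges in $\partial\Omega$. If $\Omega=\emptyset$, put $L=1$. Let $n_i$ be the number of tile vertices over $X_i$, and set
\[
n=\sum_in_i,\qquad m=N-\sum_ik_in_i .
\]
The tile edges of each type $a_j$ or $b_j$ define a partial permutation of the $n_i$ vertices over $X_i$. At most $L$ vertices lie on $\partial\Omega$. Every other vertex has all its edges and is the first corner of exactly one tile. So each partial permutation is undefined at no more than $L$ points, the relator fixes all but at most $L$ points, and the number of tiles over $X_i$ is between $n_i-L$ and $n_i$.

\begin{proposition}\label{prop-bdry}
For small $\eps$ we have $|Y|\le7m$ and $L\le\zeta^2m$. Moreover,
\begin{equation}\label{eq-growth}
|\{A\eps\le w\le\delta\}|\le K\delta^{1/20}|Y|\qquad(A\eps\le\delta\le\delta_0/2).
\end{equation}
\end{proposition}

\begin{proof}
Let $F(\delta)$ be the left side of \eqref{eq-growth}. Lemma \ref{lem-collar} gives $F(2\delta)\ge\frac{25}{24}F(\delta)$ for $A\eps\le\delta<\delta_0/2$. Hence $F(\delta)\le K\delta^{1/20}F(\delta_0/2)$. By \eqref{eq-sandwich}, $F(\delta_0/2)\le F(K\sqrt\eps)+|Y|$. So $F(\delta_0/2)\le2|Y|$ for small $\eps$, which proves \eqref{eq-growth}.

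If $\Omega=\emptyset$, then $m=N$ and the other claims hold for large $N$. Otherwise \eqref{eq-sandwich} and \eqref{eq-growth} give
\[
L\le K|\Ne_1(\partial\Omega)|\le K\eps^{1/40}|Y|.
\]
A tile over $X_i$ has area $(4h_i-2)\pi$ minus its angle sum, and the angles at an interior vertex add up to $2\pi$. Thus $|\Omega|$ differs from $2\pi\sum k_in_i$ by at most $KL$. Since $|S|=2\pi N$, the area $|Y|$ differs from $2\pi m$ by at most $KL$. Both claims follow.
\end{proof}

\subsection{A labelled graph}
The injectivity radius of $S$ is bounded below in terms of $\M$. So $S$ has a geodesic triangulation with edges of length at most $1$, degrees at most $C$, and at most $C$ vertices in any unit ball \cite[Lemma 2.1]{KM1}. Put it in general position with respect to the tiles.

Take the union of the tile edges and the part of this triangulation that lies in $Y$. No component of $\Omega$ fits inside a triangle, so all faces are discs. At most $KL$ new vertices appear on $\partial\Omega$. On each boundary edge, collapse to the initial vertex an initial segment containing these new vertices.

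The result is a cellular graph $\Theta\subset S$. Its vertices are the tile vertices and the \emph{$Y$-vertices}, which are the vertices of the triangulation inside $Y$. The number $V$ of $Y$-vertices is at most $C(|Y|+KL)\le Cm$. There are three kinds of edges:
\begin{itemize}
\item tile edges;
\item \emph{inner edges}, which are the edges of the triangulation that avoid $\Omega$;
\item at most $KL$ \emph{interface edges}, each of length at most $K$.
\end{itemize}

Fix a bounded fundamental domain for $\Gamma$ in $\Ho$, and lift the image of each $Y$-vertex to it. For each $i$ fix a lift of the leaf $X_i$ with its base vertex. Lift each tile vertex over $X_i$ so that its tangent plane is near this lifted base vertex. Every oriented edge then has a \emph{label} $\gamma\in\Gamma$: its lift from the chosen initial point ends at the $\gamma$-translate of the chosen terminal point.

The label of a tile edge is determined by its type. Inner edges have at most $C$ possible labels, and interface edges at most $K$. If a connected subgraph carries $\pi_1(S)$, the products of labels along its loops form the group $\Sigma$. So such a subgraph, as an abstract labelled graph, determines the class $\Sigma$.

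\subsection{Colours}
At the chosen lift of a $Y$-vertex, the unit normal of the surface is a vector in a fixed compact subset of $\mathbb R^{3,1}$. The \emph{colour} of the vertex is the cube containing this vector in a grid of mesh $\eta$. There are at most $K$ colours. The normal changes by $O(\eps)$ along an inner edge. So, when $\eps\le\eta$, the colour of one end of an inner edge leaves at most $C$ possibilities for the colour of the other end.

\begin{proposition}\label{prop-colour}
Given $c>0$, we can choose $\X$ and $\eta$ so that, for small $\eps$, each colour occurs at no more than $cN$ of the $Y$-vertices.
\end{proposition}

\begin{proof}
Let $\X$ consist of all closed leaves of area at most $A_0$, where $A_0$ is large in terms of $c$. Any set $Z$ of $Y$-vertices has at most $C|\Ne_1(Z)|$ elements. By \eqref{eq-lip}, \eqref{eq-sandwich} and \eqref{eq-growth}, we can therefore fix $\delta\in(0,\delta_0)$ so that, for small $\eps$, at most $cN/2$ of the $Y$-vertices have $w\le\delta$.

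Suppose that no mesh works. Then there are meshes $\eta_j\to0$ and classes $\Sigma_j\in\Su_{\eps_j}$, with $\eps_j\to0$, each having at least $cN_j/2$ vertices of one colour at which $w\ge\delta$. Pass to a subsequence so that $\mu^+(\Sigma_j)\to\mu$ and the colours converge to the normal vector of a plane.

The unit balls about these vertices accumulate in the image $Q$ of a closed disc of radius $C$ in that plane. Hence $\mu(Q)\ge c/C$. The set $Q$ contains a point with $w\ge\delta$, so its leaf is not in $\X$. Theorem \ref{thm-ratner} then gives $\mu(Q)\le C/A_0$. This is a contradiction for large $A_0$.
\end{proof}

\subsection{Removing a dual tree}
Each tile has two sides of type $b_1$. Joining tiles across these sides divides them into \emph{strips}, each of which is a path or a cycle of tiles. At most $L$ strips are paths. Let $z$ be the number of cyclic strips.

In the relator, a single side of type $a_1$ lies between the two sides of type $b_1$. Along a cyclic strip these sides form a cycle of the partial permutation $a_1$, and distinct strips give distinct cycles. Hence
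\begin{equation}\label{eq-cycles}
\text{the partial permutations $a_1$ have at least $z$ cycles in total.}
\end{equation}

Choose a dual spanning tree in each strip, and extend these trees to a spanning tree of the dual graph of $\Theta$. Delete from $\Theta$ the edges that cross this tree. The remaining graph $\Theta'$ contains every vertex, and its complement is a disc. So it is connected and carries $\pi_1(S)$. It has $N+1$ more edges than vertices.

The graph $\Theta'$ has at most $L+z$ edges of type $b_1$. A deleted tile edge of another type lies on $\partial\Omega$ or joins two different strips. So there are at most $2L+z$ of these.

The edges of $\Theta'$ that are not tile edges contain a forest that covers the $Y$-vertices and has exactly one tile vertex in each tree. If $\Omega=\emptyset$, we take a spanning tree with any root. Let $m'$ be the number of non-tile edges of $\Theta'$ outside the forest, and let $e'$ be the number of tile edges of $\Theta'$. Then
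\begin{equation}\label{eq-euler}
e'-n+m'\in\{N+1,N+2\},\qquad|m'-m|\le KL .
\end{equation}
The first statement is the count of edges and vertices above. For the second, restrict the dual tree to the tiles. This gives a forest with at most $L$ components, since $Y\neq\emptyset$. So the number of deleted tile edges is within $KL$ of $n$, and $e'$ is within $KL$ of $\sum(2h_i-1)n_i$. The second statement now follows from the first.

\section{Counting the graphs}\label{sec-count}

Put
\[
q=\min(m,cN),\qquad\E(x)=(KN/x)^{Kx}\quad(1\le x\le N).
\]
The function $\E$ is increasing. It absorbs fixed powers of $N$, and it bounds $N^d/d!$ for $d\le\min(Kx,N)$. By Proposition \ref{prop-bdry}, we may assume that $KL\le q$.

We fix the integers $n_i$, $V$, $L$, $z$, $m'$ and the numbers of tile edges of each type in $\Theta'$. There are at most $N^K$ choices of these parameters.

We record either $\Theta'$, or $\Theta'$ with all the tile edges restored. Either graph, with its labels, determines $\Sigma$. For each $\Sigma$ fix an ordering of the non-tile half-edges at each vertex. The half-edges at any vertex are now distinguished from one another, so an automorphism of the graph that fixes a vertex is trivial.

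Now number the tile vertices over each $X_i$ in all possible ways. Since $n\le N$,
\begin{equation}\label{eq-number}
\text{each class gives at least }N^{-1}\prod_in_i!\text{ different numbered graphs.}
\end{equation}

\subsection{The edges in $Y$}

\begin{proposition}\label{prop-Y}
Given the numbered tile vertices, there are at most $C^mq^{m'}\E(L)$ possibilities for the $Y$-vertices and the non-tile edges of $\Theta'$, with their labels, colours and orderings.
\end{proposition}

\begin{proof}
First record the number of interface half-edges at each tile vertex. This can be done in at most $\E(L)$ ways.

Next explore the forest depth first. Record the degree of each $Y$-vertex. For each half-edge record its kind, its label, and whether it leads to the parent, to a child, or to neither. There are at most $C^VK^{KL}$ records.

Then record the colours in the order of exploration. There are at most $C$ choices at a vertex reached by an inner edge, and at most $K$ choices at each of the other vertices, of which there are at most $KL$.

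It remains to pair $2m'$ half-edges. Take the first unpaired one. If it is an interface half-edge, it has at most $KL\le q$ possible partners. If it is inner, its partner lies at a vertex with one of $C$ colours. By Proposition \ref{prop-colour}, it then has at most $C\min(V,cN)\le Cq$ possible partners. So there are at most $(Cq)^{m'}$ pairings. Since $V\le Cm$ and $m'\le2m$, the proposition follows.
\end{proof}

\subsection{The tile edges}

\begin{proposition}\label{prop-three}
The number of classes with the given parameters is at most
\[
\mathcal R\cdot(Cq)^m\prod_i(n_i!)^{k_i},
\]
where $\mathcal R$ may be taken to be any of
\[
\text{\rm(i) }N^{KL},\qquad\text{\rm(ii) }N^{KL+K\sqrt N-z/2},\qquad\text{\rm(iii) }\E(L+z)\ \text{ if }L+z\le N .
\]
\end{proposition}

\begin{proof}
For (i) and (ii) we record all tile edges. Extend the partial permutations to permutations. The value of each relator moves at most $L$ points. So there are at most $N^{KL}$ choices for these values and for the edges that were added. By \eqref{eq-frob}, the tile edges can be chosen in at most $N^{KL}\prod(n_i!)^{2h_i-1}$ ways. Proposition \ref{prop-Y}, \eqref{eq-euler} and \eqref{eq-number} give (i).

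For (ii), let $s=\lceil\sqrt N\rceil$. The mean of $s^{\#\text{cycles}}$ over $S_{n_i}$ is $\binom{n_i+s-1}{s-1}\le(2N)^s$. So the proportion of permutations with at least $z_i$ cycles is at most $(2N)^sN^{-z_i/2}$. Choose $a_1$ first, subject to \eqref{eq-cycles}. Then choose the other generators freely, except for the last pair. Since $h_i\ge2$, that pair does not include $a_1$. By \eqref{eq-frob} it can be chosen in at most $e^{3\sqrt N}n_i!$ ways. Summing over the decompositions $z=\sum z_i$, we gain the factor $N^{K\sqrt N-z/2}$ over the bound (i).

For (iii) we record only the tile edges of $\Theta'$. A type other than $b_1$ has $n_i-d$ edges, with $d\le K(L+z)$. The number of such partial permutations is
\[
\binom{n_i}{d}^2(n_i-d)!\ \le\ n_i!\,N^{-d}\Big(\frac{N^d}{d!}\Big)^2\ \le\ n_i!\,N^{-d}\,\E(L+z).
\]
The type $b_1$ has $d\le L+z$ edges, and the number of choices is $\binom{n_i}{d}^2d!\le N^d\,\E(L+z)$. So the tile edges of $\Theta'$ can be chosen in at most
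\[
\prod_i(n_i!)^{2h_i-1}\cdot N^{\,e'-\sum(2h_i-1)n_i}\,\E(L+z)
\]
ways. By \eqref{eq-euler}, the exponent of $N$ is at most $m-m'+2$. Multiply by the bound of Proposition \ref{prop-Y} and use \eqref{eq-number}. Since $L\le q\le N$,
\[
N^{m-m'}q^{m'}=q^m(N/q)^{m-m'}\le q^m(N/L)^{KL},
\]
and (iii) follows.
\end{proof}

\subsection{Proof of Lemma \ref{lem-main}}
Recall that $L\le\zeta^2m$. We claim that, for small $\zeta$ and large $N$, we can always take
\begin{equation}\label{eq-R}
\mathcal R\le2^m(N/m)^{m/4}.
\end{equation}
\begin{itemize}
\item If $m\le N^{3/4}$, use (i), together with $N^{KL}\le(N/m)^{4K\zeta^2m}$.
\item If $z\le\zeta m$, use (iii), together with $\E(L+z)\le\E(2\zeta m)=(K/2\zeta)^{2K\zeta m}(N/m)^{2K\zeta m}$.
\item If $m>N^{3/4}$ and $z>\zeta m$, use (ii). Its exponent is at most $K\zeta^2m+K\sqrt N-\zeta m/2$, which is negative.
\end{itemize}
This proves \eqref{eq-R}.

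Since $n_i\le N/k$, Stirling's formula gives $\prod(n_i!)^{k_i}\le N^K(N/ek)^{N-m}$. Also $q\le\sqrt{cmN}$. So the number of classes with the given parameters is at most
\[
N^K\Big(\frac N{ek}\Big)^N\big(2Cek\sqrt c\,\big)^m\Big(\frac mN\Big)^{m/4}.
\]
Here $C$ and $k$ depend only on $\M$. We choose $c$ so that $2Cek\sqrt c\le\frac12$.

We have $m\ge L/\zeta^2\ge\zeta^{-2}$. Therefore $2^{-m}(m/N)^{m/4}$ is at most $N^{-1/(8\zeta^2)}$ when $m\le\sqrt N$, and at most $2^{-\sqrt N}$ otherwise. Sum over the $N^K$ choices of parameters. If $\zeta$ is small enough in terms of $K$ and $b$, the number of classes with $Y\ne\emptyset$ is at most $\frac12N^{-b}(N/ek)^N$ for large $N$.

Finally, a class with $Y=\emptyset$ covers some $X_i$. If $X_i\notin\X_0$, then $k_i>k$. By Theorem \ref{thm-mp} there are at most $N^K(N/ek_i)^N$ such classes, which is exponentially smaller than $(N/ek)^N$. This proves Lemma \ref{lem-main} and completes the proof of Theorem \ref{thm-top}. \qed

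\end{document}
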